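\documentclass[11pt, reqno, twoside]{amsart}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem{claim}[theorem]{Claim}

\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{fact}[theorem]{Fact}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Hq}{\mathbb{H}}
\newcommand{\Rt}{\tilde{\mathbb{R}}}
\newcommand{\Pin}{\operatorname{Pin}}
\newcommand{\SWF}{\mathit{SWF}}
\newcommand{\wid}{\operatorname{wd}}
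\newcommand{\ev}{\operatorname{ev}}

\title{ON THE WIDTH OF HOMOLOGY SPHERES AND KNOTS UP TO COBORDISM}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A $3$-manifold has width at most $w$ if it admits a Morse function all of whose level surfaces have genus at most $w$. This condition allows arbitrarily long connected sums and amalgamations of simple pieces, so it bounds neither the Heegaard genus nor the simplicial volume. Building on Hakamada's method of spectrum caps, we prove that width remains unbounded when it is minimized over homology cobordism classes. More precisely, the classes of width at most $w$ form a subgroup of the homology cobordism group, and the quotient has infinite rank for every $w$. The main step is a $10/8$-type inequality for surgeries on Brunnian links, whose correction term depends only on the width of a homology cobordant manifold. It is proved by constructing a spectrum cap without computing any Floer spectrum of the homology spheres involved. As an application, we show that the smooth concordance group is not generated by the knots of bounded tunnel number, even together with all of their iterated cables.
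\end{abstract}

\maketitle

\section{Introduction}

Let $Y$ be an oriented integral homology $3$-sphere, and let $[Y]$ be its class in the smooth homology cobordism group $\Theta^3_\Z$. One would like to know how simple a representative of $[Y]$ can be. Myers \cite{Mye83} showed that there is always a hyperbolic one, but many smaller families are known not to suffice. Hendricks--Hom--Lidman \cite{HHL21} proved that surgeries on knots of bounded Seifert genus do not generate $\Theta^3_\Z$, and Hendricks--Hom--Stoffregen--Zemke \cite{HHSZ22} proved the same for Seifert fibered homology spheres. F.~Lin \cite{FLin25} studied subgroups generated by hyperbolic homology spheres under constraints on their geometry. Very recently, Mares--Nozaki--Taniguchi \cite{MNT26} showed that graph homology spheres do not generate $\Theta^3_\Z$, and Daemi--Liu--Miller Eismeier \cite{DLM26} found classes all of whose representatives have large Dehn surgery number.

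We consider the complexity that comes from the thin position of Scharlemann--Thompson \cite{ST94}. Let $M$ be a compact, connected, oriented $3$-manifold which is closed or has a torus as its boundary. In the second case, we require Morse functions to have $\partial M$ as their top level. Writing $g(\Sigma)$ for the sum of the genera of the components of a closed surface $\Sigma$, we define the \emph{width} of $M$ by
\[
\wid(M) = \min_{h \text{ Morse}} \ \max_{t \text{ regular}} \ g\bigl(h^{-1}(t)\bigr).
\]
The width of a knot is the width of its exterior. Width is at most the Heegaard genus, and it is often far smaller. For example (see Section~\ref{subsec:width}):
\begin{itemize}
    \item the width of a connected sum of closed manifolds is at most the largest width of a summand;
    \item every Seifert fibered homology sphere has width at most $2$;
    \item a connected sum of iterated cables of knots of tunnel number at most $t$, where $t \ge 1$, has width at most $t+2$, and so does every Dehn surgery on it.
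\end{itemize}
Manifolds that have triangulations of bounded pathwidth also have bounded width \cite{HSW19}. By the first property, the classes represented by homology spheres of width at most $w$ form a subgroup $\Theta_w \subset \Theta^3_\Z$. The results above leave open whether $\Theta_w = \Theta^3_\Z$ for some $w$. One difficulty is that a lower bound for width has to stay bounded on the multiples of a fixed class, so it cannot be the size of an additive invariant.

Our first main result answers this question in the negative.

\begin{theorem}\label{thm:main}
    For every integer $w \ge 0$, there is a knot $K \subset S^3$ of tunnel number at most $3w+8$ with the following property. For every $n \ge 1$, neither $\#^n S^3_{-1}(K)$ nor $S^3_{-1}(\#^n K)$ is homology cobordant to a homology sphere of width at most $w$.
\end{theorem}

Since $S^3_{-1}(K)$ itself has width at most $3w+9$, the theorem determines the least width in its class up to a factor of about three. It also has the following consequence.

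\begin{corollary}\label{cor:theta}
    For every $w \ge 0$, the group $\Theta^3_\Z/\Theta_w$ has infinite rank.
\end{corollary}

Our second main result concerns the smooth concordance group $\mathcal{C}$. Let $\mathcal{C}_w \subset \mathcal{C}$ be the subgroup generated by the knots of width at most $w$.

\begin{theorem}\label{thm:concordance}
    For every $w \ge 1$, the group $\mathcal{C}/\mathcal{C}_w$ has infinite rank. In particular, for every $t$, the knots of tunnel number at most $t$ and all of their iterated cables generate a subgroup of $\mathcal{C}$ of infinite corank.
\end{theorem}

\begin{remark}
    The subgroup $\Theta_2$ contains all Seifert fibered homology spheres, so Corollary~\ref{cor:theta} extends the non-generation theorem of \cite{HHSZ22}. It is of a different nature from \cite{MNT26}. On the one hand, $\Theta_w$ contains connected sums and amalgamations with arbitrarily many hyperbolic pieces. On the other hand, we obtain no uniform statement for graph manifolds whose JSJ trees are highly branched. Our examples are obtained both by $+1$-surgery and by $-1$-surgery on knots, so the Fr{\o}yshov invariant and the invariant $q_3$ used in \cite{DLM26} vanish on them.

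    If tunnel number is replaced by bridge number, non-generation of $\mathcal{C}$ follows from the torsion order in knot Floer homology \cite{JMZ20, DHST21}. That argument does not apply to tunnel number, because torus knots have tunnel number one and arbitrarily large torsion order.
\end{remark}

We deduce these results from a constraint on intersection forms. Let $m \ge 3$. We say that a link $L \subset S^3$ is \emph{Brunnian of length $m$} if it is partitioned into nonempty sublinks $L_1, \dots, L_m$ such that $L \setminus L_i$ is an unlink for every $i$. All linking numbers of such a link vanish. For $0 \le i \le m$, let $Y_i(L)$ be the homology sphere obtained by $-1$-surgery on the components of $L_1 \cup \dots \cup L_i$ and $+1$-surgery on the remaining components.

\begin{theorem}\label{thm:inequality}
    Let $w \ge 0$ and $r = w+3$. Let $L$ be a Brunnian link of length $3r$, and suppose that $Y = Y_{2r}(L)$ has Rokhlin invariant zero. If $[Y] \in \Theta_w$, then every smooth, compact, spin $4$-manifold $W$ with boundary $Y$ satisfies
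    \[
    b^+(W) \ge -\frac{1}{8}\sigma(W) - w - 1.
    \]
\end{theorem}

The proof follows the strategy of Hakamada \cite{Hak26}. He closes up the relative Bauer--Furuta map of a spin $4$-manifold by a \emph{spectrum cap}, that is, a stable map from the Floer spectrum of the boundary to a representation sphere which need not come from any $4$-manifold. The composite is a map between representation spheres, so the obstructions of Furuta \cite{Fur01} and Hopkins--Lin--Shi--Xu \cite{HLSX22} apply to it. The caps in \cite{Hak26} are read off from the computation of the Floer spectra of almost-rational plumbed homology spheres by Dai--Sasahira--Stoffregen \cite{DSS26}.

No such computation is available for the manifolds in Theorem~\ref{thm:inequality}, and we build the cap from two other inputs. Let $a$ be the Euler class of the sign representation of $\Pin(2)$.
\begin{enumerate}[label=(\roman*)]
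    \item The Floer spectra of $Y_0(L), \dots, Y_{3r}(L)$ are joined by $\Pin(2)$-equivariant maps, each of which factors through the sphere spectrum when only the circle action is remembered.
    \item If $Z$ has width at most $w$, then the exchange of the two factors of $\SWF(Z) \wedge \SWF(Z)$ becomes essentially trivial after multiplication by $a^{w+2}$.
\end{enumerate}
Together, these allow us to divide a given cap by $a$ again and again, until its target has dimension at most $w+2$. Theorem~\ref{thm:main} then follows from an explicit family of Brunnian links whose surgeries violate the inequality.

\subsection*{Sources of ideas}
Spectrum caps, and their use with the $10/8$-inequality, are due to Hakamada \cite{Hak26}. The term \emph{ghost} and Lemma~\ref{lem:divide} are modeled on the ghost lemma for triangulated categories (see \cite{Chr98}). Comparing Bauer--Furuta maps by removing neighborhoods of spheres, as in Lemma~\ref{lem:surgery_ghost}, is in the spirit of \cite{DSS26}. The role of $a$ as the effect of a stabilization comes from J.~Lin \cite{JLin23}, and Proposition~\ref{prop:width_exchange} is a relative of the bridge number bound of Juh\'asz--Miller--Zemke \cite{JMZ20}. The inclusion--exclusion procedure in Construction~\ref{con:link} is a standard way to make Brunnian braids (see \cite{Sta99}), and the spin fillings are obtained by the method of Kaplan \cite{Kap79}.

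\section{Floer Spectra and Relative Bauer--Furuta Maps}

This section fixes notation and states the results from stable homotopy theory and gauge theory that we use. All manifolds are smooth and oriented.

\subsection{Equivariant stable maps}

Let $G = \Pin(2)$, and let $T = S^1$ be its identity component. We write $\Rt$ for the sign representation of $G/T$ and $\Hq$ for the quaternionic representation. A \emph{$G$-map} is a morphism in the stable homotopy category of $G$-spectra indexed on $\R^\infty \oplus \Rt^\infty \oplus \Hq^\infty$ \cite{LMS86}, and similarly for a \emph{$T$-map}. For a dualizable spectrum $X$, we denote the dual by $DX$ and the evaluation by $\ev \colon X \wedge DX \to S^0$. The map that exchanges the factors of $X \wedge X$ is denoted by $\tau$.

\begin{definition}
    A dualizable $G$-spectrum is \emph{of Floer type} if its geometric $T$-fixed point spectrum is $G/T$-equivariantly equivalent to $S^0$. Let $X$ and $X'$ be of Floer type. For a $T$-map $f \colon X \to X'$, let $\deg_T f$ be its degree on geometric $T$-fixed points. For a $G$-map $f \colon X \to \Sigma^{k\Rt}X'$, let $\deg_G f$ be its degree on geometric $G$-fixed points. A $G$-map $f\colon X \to X'$ is \emph{local} if $\deg_T f = \pm 1$ and $\deg_G f = \pm 1$.
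\end{definition}

These degrees are defined up to sign, and they are multiplicative under composition and smash product. Spectra of Floer type are closed under duals and smash products, and $\ev$ is local for such spectra. For a $G$-map $f \colon X \to X'$, we have $\deg_T f \equiv \deg_G f \pmod 2$.

Let $a \colon S^0 \to S^{\Rt}$ be the inclusion, so that $\deg_G a = 1$. A $G$-map $f \colon X \to X'$ is \emph{divisible by $a^k$} if $f = a^k f'$ for some $f' \colon X \to \Sigma^{-k\Rt}X'$. Put $C_k = S(k\Rt)_+$, where $S(k\Rt)$ is the unit sphere. There is a cofiber sequence
\[
C_k \xrightarrow{\ \pi_k\ } S^0 \xrightarrow{\ a^k\ } S^{k\Rt},
\]
and $C_1 = (G/T)_+$. We use the following standard facts.

\begin{fact}\label{fact:divisible}
    A $G$-map $f \colon X \to X'$ is divisible by $a^k$ if and only if $f \wedge \pi_k \colon X \wedge C_k \to X'$ is zero. In particular, $f$ is divisible by $a$ if and only if it is zero as a $T$-map. Moreover, $a^k \wedge 1_{C_k} = 0$, as the homotopy $v \mapsto (sv, v)$, $s \in [0, \infty]$, shows.
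\end{fact}

\begin{fact}\label{fact:T}
    The $G$-maps $(G/T)_+ \wedge S^i \to X$ correspond naturally to the elements of $\pi_i^T(X)$. We have $\pi_i^T(S^0) = 0$ for $i < 0$, and $\deg_T \colon \pi_0^T(S^0) \to \Z$ is an isomorphism.
\end{fact}

\begin{fact}\label{fact:epsilon}
    Let $\varepsilon \in \pi_0^G(S^0)$ be the class of the reflection of $S^{\Rt}$. Then $\deg_T \varepsilon = -1$, $\deg_G \varepsilon = 1$, and $a\varepsilon = a$.
\end{fact}

Changing the identification of a representation with $\Rt^k$ multiplies a map by a power of $\varepsilon$. This has no effect on maps divisible by $a$, nor on degrees up to sign, so we suppress such identifications.

The obstruction that we need is the following form of Furuta's theorem. Its sharp version is due to Hopkins--Lin--Shi--Xu \cite{HLSX22}, but the weaker bound is enough here.

\begin{theorem}[\cite{Fur01}]\label{thm:furuta}
    Let $p \ge 1$ and $q \ge 0$. If there is a $G$-map $S^{p\Hq} \to S^{q\Rt}$ with $\deg_G = \pm 1$, then $q \ge 2p+1$.
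\end{theorem}

\subsection{Floer spectra and cobordism maps}

Manolescu \cite{Man03, Man14} associates a $T$-spectrum $\SWF(Y)$ to a rational homology sphere $Y$ with a spin$^c$ structure, and a $G$-spectrum when the structure is spin. In the spin case, $\SWF(Y)$ is a formal suspension $\Sigma^{\rho\Hq}X$ of a spectrum $X$ of Floer type, with $\rho \in \Q$. If $Y$ is an integral homology sphere with Rokhlin invariant zero, then $\SWF(Y)$ is itself of Floer type. For a disjoint union, $\SWF$ is the smash product over the components, and $\SWF(\emptyset) = \SWF(S^3) = S^0$.

We need one more example. Let $R \cong \R P^3$ be the boundary of the disk bundle over $S^2$ with Euler number $-2$. Since $R$ has positive scalar curvature, its Floer spectra are spheres. They are $S^{\frac{1}{16}\Hq}$ for the spin structure that extends over the disk bundle, and $S^{-\frac{1}{16}\Hq}$ for the other one.

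In the next theorem, a cobordism $W \colon Y \to Y'$ is compact and connected, satisfies $b_1(W) = 0$, and has disjoint unions of rational homology spheres as its ends. The identifications of the ends, including those of the spin or spin$^c$ structures, are part of the data.

\begin{theorem}\label{thm:BF}
    A spin$^c$ cobordism $(W, \mathfrak{t})$ and a spin cobordism $W$ determine, respectively, a $T$-map and a $G$-map
    \begin{align*}
    \Phi_{W, \mathfrak{t}} &\colon \Sigma^{\frac{c_1(\mathfrak{t})^2 - \sigma(W)}{8}\C}\SWF(Y) \to \Sigma^{b^+(W)}\SWF(Y'), \\
    \Phi_W &\colon \Sigma^{-\frac{\sigma(W)}{16}\Hq}\SWF(Y) \to \Sigma^{b^+(W)\Rt}\SWF(Y').
    \end{align*}
    The second restricts to the first, and the following hold.
    \begin{enumerate}[label=(\arabic*)]
        \item The maps are invariant under diffeomorphisms that respect the identifications of the ends. Reordering the components of an end permutes the corresponding smash factors.
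        \item We have $\deg_G \Phi_W = \pm 1$. If $b^+(W) = 0$, then $\deg_T \Phi_{W, \mathfrak{t}} = \pm 1$.
        \item Gluing an outgoing boundary component of one cobordism to an incoming boundary component of another composes the maps along the corresponding factor. In particular, $\Phi_{W \# W'} = \Phi_W \wedge \Phi_{W'}$.
        \item If $W$ contains an embedded $2$-sphere with trivial normal bundle whose class in $H_2(W; \R)$ is nonzero, then $\Phi_{W, \mathfrak{t}} = 0$.
    \end{enumerate}
\end{theorem}

The construction and parts (1) and (2) are due to Manolescu \cite{Man03} and Khandhawit \cite{Kha15}. Part (3) is Manolescu's gluing theorem \cite{Man07}; see \cite{KLS23} for disconnected ends, and \cite{Man14, DSS26} for the $G$-equivariant setting. Part (4) is the vanishing result of Khandhawit--Lin--Sasahira \cite[Section 1]{KLS23}, which we use only for $T$-maps. Note that, by (2), a homology cobordism between homology spheres with Rokhlin invariant zero induces local maps in both directions.

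\section{Spectrum Caps from Chains of Ghosts}

In this section, which is purely homotopy theoretic, we prove the existence theorem for spectrum caps. All spectra denoted by $X$ or $M$ are of Floer type.

\subsection{Ghosts}

\begin{definition}
    Let $k \ge 0$. A \emph{spectrum cap of height $k$} for $X$ is a $G$-map $\phi \colon X \to S^{k\Rt}$ with $\deg_G \phi = \pm 1$.
\end{definition}

\begin{definition}
    A \emph{ghost} is a local map $f \colon X \to X'$ which, as a $T$-map, has a factorization
    \[
    X \xrightarrow{\ v\ } S^0 \xrightarrow{\ u\ } X'.
    \]
\end{definition}

Since $f$ is local, we have $\deg_T u = \pm 1$ and $\deg_T v = \pm 1$. The dual of a ghost, the smash product of two ghosts, and the composite of a ghost with a local map on either side are again ghosts. A long chain of ghosts has two useful effects. The first is divisibility.

\begin{lemma}\label{lem:divide}
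    Let $\alpha \colon X \to X'$ be a composite of $r$ ghosts, and let $\phi \colon X' \to S^{k\Rt}$ be a $G$-map with $k \ge r$. Then $\phi\alpha$ is divisible by $a^r$.
\end{lemma}

\begin{proof}
    Suppose first that $r = 1$, and write $\alpha = uv$ as a $T$-map. Then $\phi u \in \pi_{-k}^T(S^0) = 0$. By Fact~\ref{fact:divisible}, we have $\phi\alpha = a\phi'$ for some $\phi' \colon X \to S^{(k-1)\Rt}$. The general case follows by induction.
\end{proof}

The second is the existence of sections over $C_r$.

\begin{lemma}\label{lem:section}
    Let $M_r \xrightarrow{\mu_r} M_{r-1} \to \cdots \xrightarrow{\mu_1} M_0$ be ghosts, and let $e \colon M_0 \to S^0$ be a local map. Then there is a $G$-map $s \colon C_r \to M_0$ with $es = \pi_r$.
\end{lemma}

\begin{proof}
    We use induction on $r$. The case $r = 0$ is trivial, since $C_0$ is a point. For $r \ge 1$, the induction hypothesis applied to the local map $e\mu_1$ gives $s' \colon C_{r-1} \to M_1$ with $e\mu_1 s' = \pi_{r-1}$. The sphere $S(r\Rt)$ is obtained from $S((r-1)\Rt)$ by attaching two cells which are exchanged by $G/T$. Thus there is a stable cofiber sequence
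    \[
    (G/T)_+ \wedge S^{r-2} \xrightarrow{\ \partial\ } C_{r-1} \xrightarrow{\ i\ } C_r \xrightarrow{\ p\ } (G/T)_+ \wedge S^{r-1},
    \]
    and $\pi_r i = \pi_{r-1}$. Write $\mu_1 = uv$ as a $T$-map. By Fact~\ref{fact:T}, we have $eu = \pm 1$, and after changing the signs of $u$ and $v$ we may assume that $eu = 1$.

    Under Fact~\ref{fact:T}, the map $\mu_1 s' \partial$ corresponds to $u\theta$ for some $\theta \in \pi_{r-2}^T(S^0)$. Hence $e\mu_1 s'\partial$ corresponds to $\theta$. But $e\mu_1 s'\partial = \pi_r i \partial = 0$. Therefore $\theta = 0$, and $\mu_1 s' = s'' i$ for some $s'' \colon C_r \to M_0$.

    Since $(es'' - \pi_r)i = 0$, we can write $es'' - \pi_r = \vartheta p$, where $\vartheta$ corresponds to an element of $\pi_{r-1}^T(S^0)$. Let $\tilde\vartheta \colon (G/T)_+ \wedge S^{r-1} \to M_0$ correspond to the image of this element under $u$. Then $e\tilde\vartheta = \vartheta$, so $s = s'' - \tilde\vartheta p$ satisfies $es = \pi_r$.
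\end{proof}

\subsection{Construction of the caps}

\begin{definition}
    We say that $X$ satisfies the \emph{exchange relation with exponent $N$} if there are local maps $f_1, f_2, f_3, f_4 \colon X \to X$ such that
    \begin{equation}\label{eq:exchange}
    a^N \, \tau \circ (f_1 \wedge f_2) = a^N (f_3 \wedge f_4)
    \end{equation}
    as $G$-maps $X \wedge X \to \Sigma^{N\Rt}(X \wedge X)$.
\end{definition}

\begin{theorem}\label{thm:cap}
    Let $N \ge 0$ and $r = N+1$, and let $X_0 \to X_1 \to \cdots \to X_{3r}$ be a chain of ghosts. Suppose that $X = X_{2r}$ satisfies the exchange relation with exponent $N$ and has a spectrum cap of some height. Then $X$ has a spectrum cap of height at most $N$.
\end{theorem}

\begin{proof}
    Let $\phi$ be a spectrum cap for $X$ of height $k \ge r$. It suffices to construct one of height $k-1$.

    Let $\alpha \colon X_r \to X$ be the composite of the middle $r$ ghosts. For $0 \le i \le r$, put
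    \[
    M_i = X_{r-i} \wedge DX_{2r+i}.
    \]
    Smashing the first $r$ ghosts with the duals of the last $r$, we obtain ghosts $M_i \to M_{i-1}$. The map
    \[
    e = \ev \circ (f_4\alpha \wedge 1) \colon M_0 = X_r \wedge DX \to S^0
    \]
    is local. By Lemma~\ref{lem:section}, there is $s \colon C_r \to M_0$ with $es = \pi_r$.

    For a $G$-map $F \colon X \wedge X \to \Sigma^{N\Rt}(X \wedge X)$, let $F^\flat$ be the composite
    \[
    X \wedge X_r \wedge DX \xrightarrow{1 \wedge \alpha \wedge 1} X \wedge X \wedge DX \xrightarrow{F \wedge 1} \Sigma^{N\Rt}(X \wedge X \wedge DX) \xrightarrow{\phi \wedge \ev} S^{(N+k)\Rt}.
    \]
    We apply this operation to both sides of \eqref{eq:exchange}. The right-hand side gives
    \[
    a^N \phi f_3 \wedge e.
    \]
    The left-hand side gives the exchange of the factors $X$ and $X_r$, followed by
    \[
    a^N (\phi f_2 \alpha) \wedge \bigl(\ev \circ (f_1 \wedge 1)\bigr).
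    \]
    By Lemma~\ref{lem:divide}, the map $\phi f_2\alpha$ is divisible by $a^r$. Consequently, $a^N \phi f_3 \wedge e$ is divisible by $a^r$.

    Now precompose with $1 \wedge s \colon X \wedge C_r \to X \wedge M_0$. Since $a^r \wedge 1_{C_r} = 0$, we obtain
    \[
    a^N \phi f_3 \wedge \pi_r = (a^N \phi f_3 \wedge e) \circ (1 \wedge s) = 0.
    \]
    By Fact~\ref{fact:divisible}, we have $a^N \phi f_3 = a^r \phi'$ for some $\phi' \colon X \to S^{(N+k-r)\Rt} = S^{(k-1)\Rt}$. Taking geometric $G$-fixed points gives $\deg_G \phi' = \pm 1$. Thus $\phi'$ is the required cap.
\end{proof}

\section{Floer Spectra of Homology Spheres of Bounded Width}

In this section, we prove that a homology sphere of width at most $w$ satisfies the exchange relation with exponent $w+2$.

\subsection{Properties of width}\label{subsec:width}

A Morse function may be perturbed so that its critical values are distinct, and we always take this to be the case. We pass freely between Morse functions and ordered handle decompositions.

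\begin{lemma}\label{lem:width}
    The following statements hold.
    \begin{enumerate}[label=(\arabic*)]
        \item A knot of tunnel number $t$ has width at most $t+1$, and Dehn filling does not increase width.
        \item For closed manifolds, $\wid(Y \# Y') \le \max\{\wid(Y), \wid(Y')\}$.
        \item Let $M$, $M'$ and $M \cup_A M'$ each have a torus as boundary, where $A$ is an annulus in $\partial M$ and in $\partial M'$. Then $\wid(M \cup_A M') \le \max\{\wid(M), \wid(M') + 1\}$.
    \end{enumerate}
\end{lemma}

\begin{proof}
    For (1), the exterior is obtained from a handlebody of genus $t+1$ by attaching $2$-handles, and a Dehn filling adds one $2$-handle and one $3$-handle. For (2), attach all handles of $Y$ except the last, and then all handles of $Y'$ except the first. For (3), build $M$, and then build $M'$ next to it. During the second stage, the levels have total genus at most $\wid(M')+1$. Finally, $A \times [0,1]$ is added as a $1$-handle followed by a $2$-handle, and the level between them has genus $2 \le \wid(M')+1$.
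\end{proof}

\begin{example}\label{ex:width}
    The complement of a regular fiber in a Seifert fibered homology sphere is made by gluing solid tori along annuli one at a time. So these homology spheres have width at most $2$. The exterior of a cable of $K$ is the exterior of $K$ with a solid torus glued along an annulus, so a cable has width at most $\max\{\wid(K), 2\}$. The exterior of a connected sum of two knots is the union of their exteriors along an annulus. By induction,
    \begin{equation}\label{eq:knot_sum}
    \wid(K_1 \# \cdots \# K_n) \le 1 + \max_i \wid(K_i).
    \end{equation}
\end{example}

\begin{lemma}\label{lem:connected}
    Let $Z$ be a homology sphere of width at most $w$. Then $Z$ has a Morse function with one local minimum and one local maximum, whose nonempty regular levels are connected and have genus at most $w$.
\end{lemma}

\begin{proof}
    Start with a Morse function realizing the width, and move all $0$-handles to the bottom. This only adds spheres to the levels. If there is more than one $0$-handle, then some $1$-handle joins two different components of the sublevel set just below it. Move this $1$-handle down until it lies immediately above the $0$-handles. Each level that it passes is changed by a tube joining two different components, so the total genus of the level is unchanged. The $1$-handle now cancels a $0$-handle. Repeating this, and then doing the same upside down, we reach a function with one local minimum and one local maximum. All of its sublevel sets and superlevel sets are connected. Since $H_1(Z) = 0$, the Mayer--Vietoris sequence shows that the regular levels are connected.
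\end{proof}

\subsection{Surgery along loops}

Let $Z$ be a homology sphere with Rokhlin invariant zero, and put $X = \SWF(Z)$. By \emph{surgery} along a circle in the interior of a spin $4$-manifold, we mean surgery with the unique framing for which the spin structure extends over the trace. Homotopic circles in a $4$-manifold are isotopic. Hence the result, as a spin manifold relative to its boundary, depends only on the free homotopy class of the unoriented circle.

For a loop $\gamma$ in $Z$, let $V_\gamma \colon Z \to Z$ be obtained from $Z \times [0,1]$ by surgery along $\gamma \times \{\frac{1}{2}\}$.

\begin{lemma}\label{lem:loop}
    For each loop $\gamma$ there is a local map $\phi_\gamma \colon X \to X$ with $\Phi_{V_\gamma} = a\phi_\gamma$. For any two loops, we have $a^2 \phi_\gamma \phi_{\gamma'} = a^2 \phi_{\gamma'}\phi_\gamma$.
\end{lemma}

\begin{proof}
    Since $\gamma$ is null-homologous, we have $H_1(V_\gamma) = 0$, the intersection form of $V_\gamma$ is a hyperbolic plane, and the belt sphere of the surgery is nonzero in $H_2(V_\gamma; \R)$. By Theorem~\ref{thm:BF}(4), the map $\Phi_{V_\gamma} \colon X \to \Sigma^{\Rt}X$ is zero as a $T$-map. Thus $\Phi_{V_\gamma} = a\phi_\gamma$ for some $\phi_\gamma \colon X \to X$. By Theorem~\ref{thm:BF}(2), we have $\deg_G \phi_\gamma = \pm 1$, so $\deg_T \phi_\gamma$ is odd. By Fact~\ref{fact:epsilon}, adding $(1 - \varepsilon)1_X$ to $\phi_\gamma$ increases $\deg_T \phi_\gamma$ by $2$, and changes neither $a\phi_\gamma$ nor $\deg_G \phi_\gamma$. We may therefore choose $\phi_\gamma$ to be local.

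    We may take $\gamma$ and $\gamma'$ to be disjoint in $Z$, so that they can be moved past each other in $Z \times [0,1]$. Then $V_\gamma \circ V_{\gamma'}$ and $V_{\gamma'} \circ V_\gamma$ are isomorphic spin cobordisms, and the second assertion follows from Theorem~\ref{thm:BF}(3).
\end{proof}

\subsection{The exchange relation}

The idea is to sweep a surface through $Z$ and to follow the double covers of $Z \times [-1,1]$ branched along it. At the end of the sweep, the two sheets have been exchanged at one end.

\begin{proposition}\label{prop:width_exchange}
    Let $Z$ be a homology sphere with Rokhlin invariant zero and $\wid(Z) \le w$. Then $X = \SWF(Z)$ satisfies the exchange relation with exponent $w+2$.
\end{proposition}

\begin{proof}
    Let $h \colon Z \to \R$ be as in Lemma~\ref{lem:connected}. Put $P = \{(x,y) \in \R^2 : |xy| \le 1\}$, give $Z \times P$ the product spin structure, and consider the proper Morse function
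    \[
    F \colon Z \times P \to \R, \qquad F(z,x,y) = h(z) + x^2 - y^2.
    \]
    Its critical points are the points $(z,0,0)$ with $z$ critical for $h$, and the index for $F$ is one more than the index for $h$. The boundary of $P$ has one component in each quadrant, and $x^2 - y^2$ is a coordinate on each component. Hence, for every regular value $t$, the compact spin $4$-manifold $U_t = F^{-1}(t)$ has four boundary components $Z_1, Z_2, Z_3, Z_4$. We number them by the quadrants and identify each with $Z$ by projection. We choose the orientation so that $U_t$ is a cobordism from $Z_2 \sqcup Z_4$ to $Z_1 \sqcup Z_3$. We also use a gradient-like vector field that is tangent to the boundary and preserves the $Z$-coordinate there. Then the diffeomorphisms given by Morse theory respect the identifications of the ends and of their spin structures.

    Choose regular values $t_0 < \dots < t_n$, one between each pair of consecutive critical values. Write $U_k = U_{t_k}$, and let $g_k \le w$ be the genus of $h^{-1}(t_k)$. Then $g_0 = g_n = 0$ and $g_{k+1} = g_k \pm 1$.

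    For $t < \min h$, the manifold $U_t$ consists of two cylinders on $Z$, given by $y > 0$ and $y < 0$. They join $Z_2$ to $Z_1$ and $Z_4$ to $Z_3$, and $U_0$ is their connected sum. For $t > \max h$, the two cylinders are given by $x < 0$ and $x > 0$. They join $Z_2$ to $Z_3$ and $Z_4$ to $Z_1$, and $U_n$ is their connected sum. Each of the four cylinders induces a local map $X \to X$. By Theorem~\ref{thm:BF}, there are therefore local maps $\iota_1, \dots, \iota_4$ with
    \begin{equation}\label{eq:ends}
    \Phi_{U_0} = \iota_1 \wedge \iota_2, \qquad \Phi_{U_n} = \tau \circ (\iota_3 \wedge \iota_4).
    \end{equation}

    \begin{claim}\label{cl:step}
        For every $k$, we have $H_1(U_k) = 0$, $\sigma(U_k) = 0$ and $b^+(U_k) = g_k$. If $|k - l| = 1$ and $g_l = g_k + 1$, then there is a loop $\gamma$ in $Z$ such that
        \begin{equation}\label{eq:step}
        a(\phi_\gamma \wedge 1) \circ \Phi_{U_l} = a^2 (\phi_\gamma \wedge \phi_\gamma) \circ \Phi_{U_k}.
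        \end{equation}
    \end{claim}

    \begin{proof}[Proof of Claim]
        The map $(z,x,y) \mapsto (z, xy)$ presents $U_k$ as a double cover of $Z \times [-1,1]$ branched along $\Sigma \times \{0\}$, where $\Sigma = h^{-1}(t_k)$. Let $N_j \subset U_k$ be the part lying over the closed $j$-th quadrant of the $(x,y)$-plane. It is mapped homeomorphically onto $Z \times [0,1]$ or $Z \times [-1,0]$, so it deformation retracts onto $Z_j$. The four sets $N_j$ cover $U_k$ and contain $\Sigma$. The intersection of any two of them is a copy of $\{h \le t_k\}$, of $\{h \ge t_k\}$, or of $\Sigma$, and so is connected. By van Kampen's theorem, $\pi_1(U_k)$ is generated by the images of the groups $\pi_1(Z_j)$. Thus $H_1(U_k) = 0$.

        Let $l = k+1$ and $g_l = g_k+1$. The critical point of $h$ between the two levels has index one, and $U_l$ is obtained from $U_k$ by surgery along the descending circle $\ell$ of the corresponding critical point of $F$. This circle lies in $\{x = 0\}$. It is the union of the two lifts of the core $\delta \subset \{h \ge t_k\}$ of the $1$-handle, which is an arc with its ends on $\Sigma$. The lift with $y \ge 0$ lies in $N_1$, and the lift with $y \le 0$ lies in $N_3$.

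        If instead $l = k-1$ and $g_l = g_k+1$, the critical point of $h$ has index two, and we argue upside down. Then $\ell$ is the ascending circle, it lies in $\{y=0\}$, and $\delta \subset \{h \le t_k\}$ is the cocore of the $2$-handle. The lift of $\delta$ with $x \ge 0$ lies in $N_1$, and the lift with $x \le 0$ lies in $N_3$.

        In both cases, $U_l$ comes from $U_k$ by surgery along a null-homologous circle. This adds a hyperbolic plane to the intersection form. Since $b_2(U_0) = 0$, the first assertion follows.

        As $\Sigma$ is connected, we can close $\delta$ to a loop $\gamma$ by a path in $\Sigma$. Let $\gamma_1 \subset N_1$ and $\gamma_3 \subset N_3$ be its two lifts. Then $\ell$ is homotopic to $\gamma_1\gamma_3^{-1}$, and $\gamma_j$ is freely homotopic to the copy of $\gamma$ in $Z_j$.

        Now glue $V_\gamma$ to $Z_1$. This amounts to surgery along $\gamma_1$, after which $\ell$ is freely homotopic to $\gamma_3^{-1}$. Hence $U_l$ with $V_\gamma$ glued to $Z_1$ is isomorphic, as a spin cobordism, to $U_k$ with copies of $V_\gamma$ glued to both $Z_1$ and $Z_3$. Theorem~\ref{thm:BF}(3) and Lemma~\ref{lem:loop} give \eqref{eq:step}.
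    \end{proof}

    Let $\mathcal{M}$ be the monoid of self-maps of $X \wedge X$ generated by all the maps $\phi_\gamma \wedge 1$ and $1 \wedge \phi_\gamma$. Each element of $\mathcal{M}$ is a smash product of two local maps. By Lemma~\ref{lem:loop}, we have $a^2 \psi\psi' = a^2 \psi'\psi$ for all $\psi, \psi' \in \mathcal{M}$. For $G$-maps $\Psi, \Psi' \colon X \wedge X \to \Sigma^{w\Rt}(X \wedge X)$, write $\Psi \sim \Psi'$ if
    \[
    a^2 \psi \Psi = a^2 \psi' \Psi' \quad \text{for some } \psi, \psi' \in \mathcal{M}.
    \]
    This relation is symmetric. It is also transitive: if $a^2\psi_1\Psi = a^2\psi_2\Psi'$ and $a^2\psi_3\Psi' = a^2\psi_4\Psi''$, then
    \[
    a^2\psi_3\psi_1\Psi = a^2\psi_3\psi_2\Psi' = a^2\psi_2\psi_3\Psi' = a^2\psi_2\psi_4\Psi''.
    \]

    Put $\Psi_k = a^{w - g_k}\Phi_{U_k}$. Multiplying \eqref{eq:step} by $a^{w - g_l + 1}$ shows that $\Psi_k \sim \Psi_{k+1}$ for every $k$. Hence $\Psi_n \sim \Psi_0$. By \eqref{eq:ends}, this means that
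    \[
    a^{w+2}\, \psi \circ \tau \circ (\iota_3 \wedge \iota_4) = a^{w+2}\, \psi' \circ (\iota_1 \wedge \iota_2)
    \]
    for some $\psi, \psi' \in \mathcal{M}$. Since $(f \wedge f') \circ \tau = \tau \circ (f' \wedge f)$ for any self-maps $f$ and $f'$ of $X$, this is a relation of the form \eqref{eq:exchange}.
\end{proof}

\section{A $\frac{10}{8}$-type Inequality for Surgeries on Brunnian Links}

In this section, we obtain ghosts from Dehn surgery and prove Theorem~\ref{thm:inequality}.

\subsection{Ghosts from changing the sign of a surgery}

For a link $J \subset S^3$ whose linking numbers vanish, let $S^3_{\pm 1}(J)$ be the result of $\pm 1$-surgery on all of its components.

\begin{lemma}\label{lem:surgery_ghost}
    The homology spheres $S^3_{+1}(J)$ and $S^3_{-1}(J)$ have the same Rokhlin invariant. If it is zero, then there is a ghost
    \[
    \SWF(S^3_{+1}(J)) \to \SWF(S^3_{-1}(J)).
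    \]
\end{lemma}

\begin{proof}
    Let $J$ have $c$ components. Let $W_1 \colon S^3_{+1}(J) \to S^3$ be the trace of $+1$-surgery, turned upside down and with its orientation reversed. Let $W_2 \colon S^3 \to S^3_{-1}(J)$ be the trace of $-1$-surgery. Both have intersection form $c\langle -1 \rangle$. Put $W = W_1 \cup_{S^3} W_2$.

    The cores of the $2$-handles meet in pairs along $J \subset S^3$ and form disjoint embedded spheres $S_1, \dots, S_c \subset W$. For suitable diagonal bases $\{e_i\}$ of $H_2(W_1)$ and $\{e_i'\}$ of $H_2(W_2)$, we have $[S_i] = e_i + e_i'$. So $[S_i]^2 = -2$, and the class $\xi = \sum_i [S_i]$ is characteristic with $\xi^2 = -2c = \sigma(W)$. As $\xi$ is represented by a sphere, the Kervaire--Milnor congruence shows that the Rokhlin invariants of the two ends agree.

    Let $\mathfrak{t}$ be the spin$^c$ structure on $W$ with $c_1(\mathfrak{t})$ dual to $\xi$. Let $\nu_i$ be a tubular neighborhood of $S_i$, and let $W^\circ$ be the closure of $W \setminus \bigcup_i \nu_i$. Since $e_i \cdot [S_j] = -\delta_{ij}$, we have $H_1(W^\circ) = 0$. Moreover, $c_1(\mathfrak{t})$ vanishes on $W^\circ$. Hence $W^\circ$ is spin, and its spin structure induces the restriction of $\mathfrak{t}$. Also, $b^+(W^\circ) = 0$ and $\sigma(W^\circ) = -c$.

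    We regard the manifolds $\partial\nu_i$ as incoming ends of $W^\circ$. Since $\langle c_1(\mathfrak{t}), [S_i] \rangle \equiv 2 \pmod 4$, the spin structure on $\partial\nu_i$ is the one that does not extend over $\nu_i$. Thus $\SWF(\partial\nu_i) = S^{-\frac{1}{16}\Hq}$. These $c$ factors cancel the suspension by $-\frac{1}{16}\sigma(W^\circ)\Hq$, and $\Phi_{W^\circ}$ becomes a local map
    \[
    f \colon \SWF(S^3_{+1}(J)) \to \SWF(S^3_{-1}(J)).
    \]

    It remains to factor $f$ as a $T$-map. The map $\Phi_{\nu_i, \mathfrak{t}}$ is a self-map of $S^{-\frac{1}{8}\C}$ with $\deg_T = \pm 1$, so it equals $\pm 1$ by Fact~\ref{fact:T}. We apply Theorem~\ref{thm:BF}(3) first along the manifolds $\partial\nu_i$ and then along $S^3$. This gives the following equalities of $T$-maps:
    \[
    \pm f = \Phi_{W, \mathfrak{t}} = \Phi_{W_2, \mathfrak{t}} \circ \Phi_{W_1, \mathfrak{t}}.
    \]
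    On each of $W_1$ and $W_2$, we have $c_1(\mathfrak{t})^2 = \sigma$ and $b^+ = 0$. So the right-hand side factors through $\SWF(S^3) = S^0$, with no suspension.
\end{proof}

\begin{proposition}\label{prop:chain}
    Let $L$ be a Brunnian link of length $m$. Suppose that one of the homology spheres $Y_i(L)$ has Rokhlin invariant zero. Then all of them do, and there is a chain of ghosts
    \[
    \SWF(Y_0(L)) \to \SWF(Y_1(L)) \to \cdots \to \SWF(Y_m(L)).
    \]
\end{proposition}

\begin{proof}
    Fix $i$ with $1 \le i \le m$. Perform $-1$-surgery on the sublinks $L_j$ with $j < i$ and $+1$-surgery on those with $j > i$. Since $L \setminus L_i$ is an unlink, the result is $S^3$, and $L_i$ becomes a link $J$ in it. The linking numbers of $L$ vanish, so those of $J$ vanish as well, and the Seifert framings are preserved. Hence $Y_{i-1}(L) = S^3_{+1}(J)$ and $Y_i(L) = S^3_{-1}(J)$. Now apply Lemma~\ref{lem:surgery_ghost}.
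\end{proof}

\subsection{Proof of the inequality}

\begin{proof}[Proof of Theorem~\ref{thm:inequality}]
    Let $Z$ be a homology sphere of width at most $w$ which is homology cobordant to $Y$. Then $Z$ has Rokhlin invariant zero, and there are local maps between $\SWF(Y)$ and $\SWF(Z)$ in both directions. We compose these maps with the two ghosts adjacent to $\SWF(Y)$ in the chain of Proposition~\ref{prop:chain}. The result is a chain of $3r$ ghosts whose term in position $2r$ is $\SWF(Z)$.

    By Proposition~\ref{prop:width_exchange}, $\SWF(Z)$ satisfies the exchange relation with exponent $w+2 = r-1$. It also has a spectrum cap of some height. Indeed, $-Z$ bounds a simply connected spin $4$-manifold, whose signature is divisible by $16$ and can be made zero by adding copies of $\pm K3$. Its Bauer--Furuta map is a cap. By Theorem~\ref{thm:cap}, $\SWF(Z)$ has a cap of height $k \le w+2$. Composing with a local map, we obtain a cap
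    \[
    \phi \colon \SWF(Y) \to S^{k\Rt}.
    \]

    Now let $W$ be a compact spin $4$-manifold with boundary $Y$. Taking connected sums of its components and performing surgery on loops, we may assume that $W$ is connected and $b_1(W) = 0$. These operations do not change $\sigma(W)$ or $b^+(W)$. Put $p = -\frac{1}{16}\sigma(W) \in \Z$ and $q = b^+(W)$. The inequality is trivial if $p \le 0$. If $p \ge 1$, then the composite
    \[
    S^{p\Hq} \xrightarrow{\ \Phi_W\ } \Sigma^{q\Rt}\SWF(Y) \xrightarrow{\ \phi\ } S^{(q+k)\Rt}
    \]
    has $\deg_G = \pm 1$. Theorem~\ref{thm:furuta} gives $q + k \ge 2p+1$, and hence $q \ge 2p - w - 1$.
\end{proof}

\section{Applications}

\subsection{Homology spheres of large width}

We now construct Brunnian links whose surgeries violate the inequality of Theorem~\ref{thm:inequality}.

\begin{construction}\label{con:link}
    Let $m \ge 3$, and let $p_1, \dots, p_m$ be the vertices of a convex polygon in the plane. For a nonempty subset $S \subset \{1, \dots, m\}$, let $D_S$ be a small disk neighborhood of the convex hull of $\{p_j : j \in S\}$. Let $D_\emptyset$ be a disk containing none of the points. Let $t_S$ be the pure braid given by the right-handed full twist on $D_S$. By convexity, $t_S$ and $t_{S \setminus \{i\}}$ give the same braid once the $i$-th strand is forgotten.

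    On the free group with one generator $t_S$ for each subset $S$, define commuting idempotent endomorphisms $\rho_1, \dots, \rho_m$ by $\rho_i(t_S) = t_{S \setminus \{i\}}$. Put $e_S = (-1)^{|S|+1} \cdot 32$, and define words
    \[
    \beta_0 = (t_{\{1, \dots, m\}})^{e_{\{1, \dots, m\}}}, \qquad \beta_i = \beta_{i-1} \cdot \rho_i(\beta_{i-1})^{-1} \quad (1 \le i \le m).
    \]
    By induction, $\beta_m$ is the product, in some order, of the $2^m$ factors $t_S^{e_S}$, one for each $S$. We have $\rho_i(\beta_i) = 1$, and since the $\rho_j$ commute, it follows that $\rho_i(\beta_j) = 1$ for all $j \ge i$. Therefore the braid $\beta_m$ becomes trivial when any one strand is forgotten. Its closure $B = B_1 \cup \dots \cup B_m$ is a Brunnian link of length $m$.
\end{construction}

For $n \ge 1$, let $L$ be either the split union of $n$ copies of $B$, or the connected sum of $n$ copies of $B$ along one fixed component. In both cases, $L$ is Brunnian of length $m$, where $L_j$ consists of the components that come from the copies of $B_j$.

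\begin{lemma}\label{lem:filling}
    For each such $L$ and each $i$, the homology sphere $Y_i(L)$ bounds a compact spin $4$-manifold $W$ with
    \[
    \sigma(W) = -2^{m+4}n \quad \text{and} \quad b^+(W) < (2^m + m)n.
    \]
    In particular, $Y_i(L)$ has Rokhlin invariant zero.
\end{lemma}

\begin{proof}
    The link $L$ is obtained from an unlink $U$ with at most $mn$ components by twisting along $2^m n$ disjoint disks. There is one disk $D_S$ for each subset $S$ in each copy of $B$, and we perform $e_S$ full twists along it. Below, sums over $S$ range over all of these disks. Since $m \ge 3$, in each copy the numbers $e_S$ with $S \supset \{j,k\}$ add up to zero, for all $j$ and $k$. The case $j = k$ shows that the twisting does not change the framings. Hence $Y_i(L)$ is given by $\pm 1$-surgery on the components of $U$ and $-1/e_S$-surgery on the circles $c_S = \partial D_S$.

    We replace each rational coefficient by the framing $0$ on $c_S$ and the framing $e_S$ on a small meridian $d_S$ of $c_S$. Let $W_0$ be the resulting $2$-handlebody, and denote the homology class of each handle by the name of its attaching circle. Each pair $c_S, d_S$ spans a unimodular plane with form $\left(\begin{smallmatrix} 0 & 1 \\ 1 & e_S \end{smallmatrix}\right)$, and these planes are mutually orthogonal. Their orthogonal complement has the basis
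    \[
    u' = u + \sum_S (u \cdot c_S)(e_S c_S - d_S),
    \]
    where $u$ runs over the components of $U$. For two components $u$ and $v$, we have
    \[
    u' \cdot v' = u \cdot v + \sum_S e_S (u \cdot c_S)(v \cdot c_S) = u \cdot v.
    \]
    It follows that $\sigma(W_0) = \sum_u u^2$ and $b^+(W_0) \le (2^m + m)n$.

    Consider the class
    \[
    \xi = \sum_u u + \sum_{|S| \text{ odd}} d_S.
    \]
    We have $\xi \cdot u = u^2$, and both $\xi \cdot c_S$ and $\xi \cdot d_S$ are even for every $S$. So $\xi$ is characteristic. The circles appearing in $\xi$ form an unlink, so $\xi$ is represented by an embedded sphere. Its square is
    \[
    \xi^2 = \sigma(W_0) + 32 \cdot 2^{m-1} n = \sigma(W_0) + 2^{m+4}n > 0.
    \]
    Take the connected sum with $\xi^2 - 1$ copies of $\overline{\C P^2}$, and tube this sphere to each exceptional sphere. This gives a characteristic sphere of square $+1$. Blowing it down, we obtain a spin $4$-manifold $W$ with the same boundary. It satisfies $b^+(W) = b^+(W_0) - 1$ and $\sigma(W) = \sigma(W_0) - \xi^2 = -2^{m+4}n$.
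\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
    Let $r = w+3$ and $m = 3r$, and let $B$ be the link of Construction~\ref{con:link}. Perform $-1$-surgery on $B_j$ for $j < 2r$ and $+1$-surgery on $B_j$ for $j > 2r$. The result is $S^3$, and we let $K$ be the image of $B_{2r}$. As $B$ has bridge number at most $m$, its exterior has Heegaard genus at most $m$. The exterior of $K$ is a Dehn filling of the exterior of $B$, so $K$ has tunnel number at most $m - 1 = 3w+8$.

    If $L$ is the split union of $n$ copies of $B$, then $Y_{2r}(L) = \#^n S^3_{-1}(K)$. If $L$ is the connected sum of $n$ copies of $B$ along $B_{2r}$, then $Y_{2r}(L) = S^3_{-1}(\#^n K)$. In either case, suppose that $[Y_{2r}(L)] \in \Theta_w$. Applying Theorem~\ref{thm:inequality} to the manifold $W$ of Lemma~\ref{lem:filling}, we obtain
    \[
    (2^m + m)n > b^+(W) \ge 2^{m+1}n - w - 1.
    \]
    This gives $(2^m - m)n < w+1$, which is impossible because $2^m - m > m > w+1$.
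\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:theta}]
    Put $w_1 = w$ and $w_{k+1} = 3w_k + 9$. Let $K_k$ be the knot given by Theorem~\ref{thm:main} for $w_k$, and put $y_k = [S^3_{-1}(K_k)]$. By Lemma~\ref{lem:width}(1), we have $y_k \in \Theta_{w_{k+1}}$. Suppose that $n_1 y_1 + \dots + n_k y_k \in \Theta_w$ with $n_k \ne 0$. Since $\Theta_w$ and $y_1, \dots, y_{k-1}$ all lie in the subgroup $\Theta_{w_k}$, we obtain $|n_k| y_k \in \Theta_{w_k}$. This contradicts Theorem~\ref{thm:main}. Hence the classes $y_k$ are linearly independent in $\Theta^3_\Z/\Theta_w$.
\end{proof}

\subsection{Concordance and tunnel number}

\begin{proof}[Proof of Theorem~\ref{thm:concordance}]
    A knot and its concordance inverse have the same width. By \eqref{eq:knot_sum}, every class in $\mathcal{C}_w$ is therefore represented by a knot of width at most $w+1$. Concordant knots have homology cobordant $-1$-surgeries. Together with Lemma~\ref{lem:width}(1), this shows that
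    \begin{equation}\label{eq:concordance}
    [J] \in \mathcal{C}_w \quad \Longrightarrow \quad [S^3_{-1}(J)] \in \Theta_{w+1}.
    \end{equation}

    Put $w_1 = w$ and $w_{k+1} = 3w_k + 12$, and let $K_k$ be the knot given by Theorem~\ref{thm:main} for $w_k + 1$. It has tunnel number at most $3w_k + 11$, so $[K_k] \in \mathcal{C}_{w_{k+1}}$. By Theorem~\ref{thm:main} and \eqref{eq:concordance}, no nonzero multiple of $[K_k]$ lies in $\mathcal{C}_{w_k}$. As in the proof of Corollary~\ref{cor:theta}, the classes $[K_k]$ are linearly independent in $\mathcal{C}/\mathcal{C}_w$.

    Finally, by Lemma~\ref{lem:width}(1) and Example~\ref{ex:width}, the knots of tunnel number at most $t$ and their iterated cables have width at most $\max\{t+1, 2\}$. This proves the last assertion.
\end{proof}

\begin{remark}
    Proposition~\ref{prop:width_exchange} uses a bound on the total genus of a level surface. Our proof gives no uniform exponent if only the genus of each component is bounded, which is the situation for general graph manifolds. We also do not know whether the knots in Theorem~\ref{thm:concordance} can be chosen to be topologically slice.
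\end{remark}

\begin{question}
    Is there an integer $w$ such that $\Theta_w$ contains the classes of all graph homology spheres? Is there an integer $w$ such that $\mathcal{C}_w$ contains the classes of all topologically slice knots?
\end{question}

\end{document}
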